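\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\sqrt{-1}}

\begin{document}
\title[Curvature estimates for the Hermitian-Yang-Mills flow]{Curvature estimates for the Hermitian-Yang-Mills flow on compact Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any holomorphic vector bundle over any compact Hermitian manifold, we prove that the curvature along the Hermitian-Yang-Mills flow is bounded, uniformly in time, by a negative power of the distance to the singular set of the Harder-Narasimhan-Seshadri filtration. The flow converges smoothly outside this set, blows up at each of its points, and has bounded Yang-Mills energy. In rank two, under a transversality condition, we find the optimal power and the exponential rate of blow-up.
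\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected Hermitian manifold of dimension $n\geq2$. The conformal class of $\omega$ contains a Gauduchon metric $\omega_G$, that is, one with $\partial\db\omega_G^{n-1}=0$. We scale $\omega_G$ so that $dv=\omega\wedge\omega_G^{n-1}/n!$ has mass one. The slope of a torsion-free coherent sheaf $\mathcal F$ is
\[
\mu(\mathcal F)=\frac1{\rank\mathcal F}\int_M c_1(\det\mathcal F)\wedge\frac{\omega_G^{n-1}}{(n-1)!},
\]
and $\mathcal F$ is stable if its nonzero subsheaves of smaller rank have smaller slope.

A holomorphic vector bundle $E$ of rank $r$ has a Harder-Narasimhan-Seshadri filtration
\begin{equation}\label{HNS}
0=\cE_0\subset\cE_1\subset\dots\subset\cE_q=E,
\end{equation}
whose quotients $\cQ_i=\cE_i/\cE_{i-1}$ are torsion-free and stable, with $\lambda_i:=2\pi\mu(\cQ_i)$ nonincreasing (\cite{Br}, \cite[Section 2]{CLZZ}). Let $\Sigma$ be the set where $Gr(E)=\bigoplus\cQ_i$ is not locally free. It is analytic, of codimension at least two. We put
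\[
X=M\setminus\Sigma,\qquad d=\min\{1,\dist(\cdot,\Sigma)\}.
\]

The Hermitian-Yang-Mills flow starting at a smooth metric $H_0$ on $E$ is
\begin{equation}\label{flow}
H^{-1}\frac{\partial H}{\partial t}=-2(\ii\Lambda_\omega F_H-\lambda\Id),\qquad H(0)=H_0,
\end{equation}
where $F_H$ is the curvature of the Chern connection $D_H$ and $\lambda$ is a constant. The solution exists for all time, by Donaldson \cite{Do} on K\"ahler manifolds and by Zhang \cite{Zh} in general.

Suppose first that $\omega$ is K\"ahler, so that (\ref{flow}) is gauge equivalent to the Yang-Mills flow. Subsequences converge smoothly outside a bubbling set \cite{HT}. Atiyah-Bott \cite{AB} and Bando-Siu \cite{BS} predicted that the limit is $Gr(E)^{**}$, and this was proved in \cite{Da,DW1,Ja,Si}. Daskalopoulos-Wentworth \cite{DW2} for $n=2$, and Sibley-Wentworth \cite{SW} for all $n$, identified the bubbling set with $\Sigma$ by comparing multiplicities. Their theorem implies that the curvature stays bounded on compact subsets of $X$, but does not say how the bound depends on the subset. Collins and Jacob \cite{CJ} gave an analytic approach, in which polynomial bounds near $\Sigma$ for the induced metrics and the second fundamental form are assumed. Li, Zhang and Zhang \cite{LZZ} proved the bound on compact subsets analytically when $q=2$ and $\lambda_1>\lambda_2$. Lam \cite{La} recently found the precise asymptotics of the flow for semistable bundles with $\Sigma=\varnothing$.

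Less is known if $\omega$ is not K\"ahler. When $\omega$ is both Gauduchon and astheno-K\"ahler ($\partial\db\omega^{n-2}=0$), Nie and Zhang \cite{NZ} obtained subsequential limits outside a bubbling set, and Chen, Li, Zhang and Zhang \cite{CLZZ} identified these limits with $Gr(E)^{**}$. For a general Gauduchon metric, \cite{CLZZ} proves that the eigenvalues of the mean curvature converge. The astheno-K\"ahler condition supplies the energy bound needed for Uhlenbeck compactness, and it is asked in \cite{CLZZ} whether that bound holds without it.

Our main result is a quantitative estimate, with no hypothesis on $\omega$ or on the filtration.

\begin{theorem}\label{T1}
Let $E$ be a holomorphic vector bundle over a compact Hermitian manifold $(M,\omega)$. There is a number $N\geq1$, depending only on the filtration (\ref{HNS}), such that every solution of (\ref{flow}) satisfies
\begin{equation}\label{main}
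|\nabla^kF_{H(t)}|_{H(t)}\leq C_k\,d^{-(k+2)N}\qquad\text{on }X\times[0,\infty)
\end{equation}
for all $k\geq0$, with constants $C_k$ independent of the point and of $t$.
\end{theorem}

One may take $N=\nu(2^r+1)$, where $\nu$ is the \L ojasiewicz exponent in (\ref{loj}). To our knowledge (\ref{main}) is new for K\"ahler metrics, and for non-K\"ahler metrics so is the resulting bound on compact subsets of $X$.

Let $\hat H=\bigoplus\hat H_i$ be the sum of the Hermitian-Einstein metrics on the bundles $\cQ_i|_X$ (see Section 2).

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, the following hold.
\begin{enumerate}
\item There are smooth isometries $\Phi_t:(Gr(E),\hat H)\to(E,H(t))$ over $X$ such that $\Phi_t^*D_{H(t)}\to D_{\hat H}$ in $C^\infty_{loc}(X)$ as $t\to\infty$.
\item $\sup_{t\geq0}\int_M|F_{H(t)}|^2_{H(t)}\,\omega^n<\infty$.
\item If $V$ is an open set meeting $\Sigma$ and $0\leq a<2$, then $\sup_Vd^a|F_{H(t)}|_{H(t)}\to\infty$ as $t\to\infty$.
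\end{enumerate}
\end{theorem}

Thus the Atiyah-Bott-Bando-Siu picture holds for bundles on every compact Hermitian manifold, the curvature blows up exactly along $\Sigma$, and the question in \cite{CLZZ} has a positive answer. By (3), no $N<1$ is possible in (\ref{main}) when $\Sigma\neq\varnothing$. We do not know whether $N=1$ always works, but it does in the following case.

\begin{theorem}\label{T3}
Suppose that $r=q=2$, and that the inclusion $\cE_1\to E$, viewed as a section of $\cE_1^*\otimes E$, vanishes transversally along $\Sigma\neq\varnothing$. Then there is a positive function $\epsilon(t)\to0$ such that, for all large $t$,
\[
|\nabla^kF_{H(t)}|_{H(t)}\leq\frac{C_k}{(d^2+\epsilon(t))^{1+k/2}},\qquad \sup_M|F_{H(t)}|_{H(t)}\geq\frac1{C\epsilon(t)}.
\]
Moreover, $\lim_{t\to\infty}t^{-1}\log\sup_M|F_{H(t)}|_{H(t)}=\lambda_1-\lambda_2$.
\end{theorem}

Here is the idea of the proof. No energy bound is available at the outset, so we replace Uhlenbeck compactness by a continuity argument. We introduce a number $\cN(H)$ which involves no derivatives of $H$. It measures the induced metrics on the $\cQ_i$ over a fixed relatively compact part of $X$, together with the constant in a Hartogs inequality for holomorphic sections. A bound on $\cN(H)$ produces holomorphic frames in which $H$ degenerates at most polynomially along $\Sigma$, and these frames give (\ref{main}). For almost critical metrics, any bound on $\cN$ improves itself to a fixed one. We construct flows which are almost critical for $t\geq1$ and have controlled $\cN$ at $t=2$. By continuity, $\cN$ stays bounded along them. It is then bounded along every flow, because any two solutions of (\ref{flow}) remain uniformly equivalent.

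Several ingredients come from earlier work. The use of a local $\db$-primitive of the second fundamental form, and the type of test function in Lemma \ref{reg}, follow \cite{LZZ}. Sections are estimated on slices in \cite{BS}. Passing from almost critical initial metrics to arbitrary ones is a strategy of \cite{DW1}. We also rely on the existence theorem for Hermitian-Einstein metrics on stable reflexive sheaves \cite{BS,CZ}, in the form given by Pan \cite{Pa}.

Section 2 collects identities for the flow and the filtration. The frames are constructed in Section 3, and Section 4 derives curvature bounds and the self-improvement from them. Theorems \ref{T1} and \ref{T2} are proved in Section 5, and Theorem \ref{T3} in Section 6.

\section{The second fundamental form of the filtration}

Write $K_H=\ii\Lambda_\omega F_H$ and $\Delta=2\ii\Lambda_\omega\partial\db=2g^{j\bar k}\partial_j\partial_{\bar k}$. Functions are integrated against $dv$. The Gauduchon condition means that $\Delta^*1=0$, and the range of $\Delta$ consists of the functions with integral zero. After multiplying $H(t)$ by $e^{-2\lambda t}$, we assume $\lambda=0$ in (\ref{flow}). Set
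\[
r_i=\rank\cQ_i,\quad m_i=\rank\cE_i,\quad \kappa^2=\sum r_i\lambda_i^2\ \ (\kappa\geq0),\quad \ell=1-\log d.
\]
The pointwise distance between two metrics is $\dis(H,G)=\sup_{v\neq0}|\log(|v|_H/|v|_G)|$. It does not increase on passing to subbundles or quotients.

Since $\Sigma$ has codimension at least two, $\{d<\delta\}$ has volume $O(\delta^4)$ and is covered by $O(\delta^{4-2n})$ balls of radius $\delta$. For $0<\delta<\frac12$, fix smooth functions $0\leq\chi_\delta\leq1$, equal to $0$ on $\{d\leq\delta\}$ and to $1$ on $\{d\geq2\delta\}$, with $|\nabla\chi_\delta|^2+|\nabla^2\chi_\delta|\leq C\delta^{-2}$.

\begin{lemma}\label{stokes}
Let $u\in C^\infty(X)$ be real with $|u|\leq A\ell$. Then
\begin{equation}\label{cut}
\Big|\int\chi_\delta\Delta u\Big|\leq CA\delta^2(1-\log\delta).
\end{equation}
If $\Delta u$ is bounded on one side by an integrable function, then $\Delta u\in L^1(X)$ and $\int_X\Delta u=0$.
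\end{lemma}

\begin{proof}
The integral in (\ref{cut}) equals $\int u\Delta^*\chi_\delta$, and $\Delta^*\chi_\delta$ is supported in $\{\delta\leq d\leq2\delta\}$. The second assertion follows by Fatou's lemma and dominated convergence.
\end{proof}

A holomorphic section $\sigma$ of a Hermitian bundle with mean curvature $K$ satisfies
\begin{equation}\label{boch}
\tfrac12\Delta|\sigma|^2=|\nabla\sigma|^2-\langle K\sigma,\sigma\rangle,\qquad
\tfrac12\Delta\log(1+|\sigma|^2)\geq\frac{|\nabla\sigma|^2}{(1+|\sigma|^2)^2}-|K|.
\end{equation}

\begin{lemma}\label{two}
Let $G,G'$ be smooth metrics on a holomorphic bundle over $X$.
\begin{enumerate}
\item If $\dis(G,G')$ is bounded and $K_G,K_{G'}\in L^1$, then $D_G-D_{G'}\in L^2$.
\item If $\dis(G,G')\leq C\ell$ and $K_G=K_{G'}$ is a multiple of $\Id$, then $D_G=D_{G'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the identity map, with $G'$ on the source and $G$ on the target. Then $\nabla\sigma=D_G-D_{G'}$. Apply Lemma \ref{stokes} to the first formula of (\ref{boch}) for (1), and to the second, in which $K=0$, for (2).
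\end{proof}

If a metric evolves by (\ref{flow}), so do the induced metrics on tensor bundles. For any smooth time-dependent section $\sigma$, the curvature term in $\Delta|\sigma|^2$ cancels against the time derivative of the metric:
\begin{equation}\label{heat}
(\Delta-\partial_t)|\sigma|^2=2|\nabla\sigma|^2+2\operatorname{Re}\langle 2g^{j\bar k}\nabla_j\nabla_{\bar k}\sigma-\partial_t\sigma,\sigma\rangle .
\end{equation}
We recall two standard consequences \cite{Do,Zh}. The last term vanishes for $\sigma=K_H$. Hence $\|K_{H(t)}\|_{L^2}$ is nonincreasing and, by Kato's inequality,
\begin{equation}\label{sub}
|K_{H(t)}|\leq e^{t\Delta}|K_{H(0)}|.
\end{equation}
It also vanishes for the identity map, in either direction, between two solutions $H(t),G(t)$ on $E$. The maximum principle and integration give
\begin{equation}\label{equiv}
\sup_{M\times[0,\infty)}\dis(H(t),G(t))<\infty,\qquad\int_0^\infty\|D_{H(t)}-D_{G(t)}\|_{L^2}^2\,dt<\infty .
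\end{equation}

Let $H$ be a metric on $E|_X$. Denote by $H_i$ the induced metric on $\cQ_i$, and by $\pi_i$ the orthogonal projection onto $\cE_i$. Under the orthogonal identification of $E$ with $Gr(E)$ we have $\db_E=\db^{gr}+\beta_H$. The second fundamental form $\beta_H$ is a $(0,1)$-form with values in $\bigoplus_{i<j}\mathrm{Hom}(\cQ_j,\cQ_i)$, and $|\beta_H|^2\leq\sum|\db\pi_i|^2$. Writing $\bigoplus D_{H_i}=\partial_H^{gr}+\db^{gr}$, we have the Gauss-Codazzi equations
\begin{equation}\label{GC}
\begin{split}
D_H&=\textstyle\bigoplus D_{H_i}+\beta_H-\beta_H^*,\\
F_H&=\textstyle\bigoplus F_{H_i}+\partial^{gr}_H\beta_H-\db^{gr}\beta_H^*-\beta_H\wedge\beta_H^*-\beta_H^*\wedge\beta_H .
\end{split}
\end{equation}

Now let $H$ be smooth on $M$, and put $\Psi_H=\sum\lambda_i(\pi_i-\pi_{i-1})$, so that $|\Psi_H|=\kappa$. Give each line bundle $\det\cE_i$ a fixed smooth metric on $M$ with constant mean curvature. This constant is $\sum_{j\leq i}r_j\lambda_j=\tr(\pi_i\Psi_H)$. Let $s_i:\det\cE_i\to\Lambda^{m_i}E$ be the natural map, and put $u_i(H)=\log|s_i|_H^2$. The saturated subsheaf $\cE_i$ is a subbundle exactly where $s_i\neq0$, so $\Sigma=\bigcup\{s_i=0\}$ (see \cite[Section 3]{CJ}). The Gauss-Codazzi equation for $\cE_i$ gives
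\begin{equation}\label{CW}
\tfrac12\Delta u_i(H)=|\db\pi_i|^2-\tr\big(\pi_i(K_H-\Psi_H)\big)\qquad\text{on }X.
\end{equation}

\begin{lemma}\label{AB}
Every smooth metric $H$ on $E$ satisfies
\[
\sum_i\|\db\pi_i\|_{L^2}^2\leq C\|K_H-\Psi_H\|_{L^2},\qquad\|K_H-\Psi_H\|^2_{L^2}\leq\|K_H\|_{L^2}^2-\kappa^2,
\]
where $C$ depends only on $r$.
\end{lemma}

\begin{proof}
The \L ojasiewicz inequality gives $u_i(H)=O(\ell)$. By Lemma \ref{stokes},
\[
\|\db\pi_i\|^2_{L^2}=\int\tr\big(\pi_i(K_H-\Psi_H)\big),
\]
which proves the first inequality. As $\Psi_H=\lambda_q\pi_q+\sum_{i<q}(\lambda_i-\lambda_{i+1})\pi_i$ and $\db\pi_q=0$, it also shows that $\int\langle K_H-\Psi_H,\Psi_H\rangle\geq0$. This proves the second.
\end{proof}

For the fixed metric $H_0$, write $H_{0,i}$ for the induced metrics, $\beta_0=\beta_{H_0}$ and $\Gamma=1+|\beta_0|^2$. We have $\Delta u_i(H_0)\leq C|s_i|^{-2}$. Thus (\ref{GC}), (\ref{CW}) and Lemma \ref{AB} give, for some $N_0\geq1$,
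\begin{equation}\label{Gam}
|F_{H_{0,i}}|+|\partial^{gr}_{H_0}\beta_0|\leq C\Gamma,\qquad\Gamma\in L^1,\qquad\Gamma\leq Cd^{-N_0}.
\end{equation}

In the next theorem, existence is due to Bando-Siu \cite{BS} in the K\"ahler case and to Chen-Zhang \cite{CZ} in the Gauduchon case. The statement with the growth estimate is contained in \cite[Theorem C]{Pa}.

\begin{theorem}\label{Pan}
Let $\mathcal F$ be a stable reflexive sheaf on $(M,\omega_G)$, with singular set $Z$. Let $\varpi$ be a resolution, biholomorphic outside $Z$, such that $\varpi^*\mathcal F/\mathrm{torsion}$ is a vector bundle, and let $h_0$ be a smooth metric on that bundle. Then $\mathcal F|_{M\setminus Z}$ has a smooth $\omega_G$-Hermitian-Einstein metric $h$, with $\dis(h,h_0)=O(|\log\dist(\cdot,Z)|)$ near $Z$.
\end{theorem}

We apply this to $\cQ_i^{**}$. The metrics $h_0$ and $H_{0,i}$ extend smoothly to vector bundles on a common resolution, and the identity map between these bundles is meromorphic. Hence $\dis(h_0,H_{0,i})\leq C\ell$. After multiplying $h$ by a smooth positive function on $M$, we obtain a metric $\hat H_i$ on $\cQ_i|_X$ with
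\begin{equation}\label{HE}
K_{\hat H_i}=\lambda_i\Id,\qquad\dis(\hat H_i,H_{0,i})\leq C\ell .
\end{equation}
The value of the constant follows from (\ref{CW}) and Lemma \ref{stokes}. These two properties determine $\hat H_i$ up to a constant factor. Indeed, by Lemma \ref{two}(2), two such metrics differ by a holomorphic endomorphism over $X$. It extends to the stable sheaf $\cQ_i^{**}$ and is therefore scalar.

\section{$C^0$-estimate in adapted frames}

We use coordinate charts containing $\overline{U_6}$, where $U_s=\{z:\max_j|z_j|<s\}$. Fix finitely many of them such that the sets $U_1$ cover $M$ and, in each chart, $E$ is trivial, each $\cE_i$ is generated by a fixed finite set of sections, and
\[
\Sigma\cap\overline{U_6}\subset\{\max(|z_1|,|z_2|)<1\}.
\]
To find such a chart at $x\in\Sigma$, take a two-plane meeting $\Sigma$ locally only at $x$, rescale the coordinates along it, and then rescale the others. For $0\leq s\leq1$ define the shells
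\[
W_s=\{z\in U_{6-s}:\max(|z_1|,|z_2|)>1+s\}.
\]
Let $\Omega\Subset X$ be the union of the shells $W_0$ of all the charts.

For a smooth metric $H$ on $E$, let $\cN(H)$ be the infimum of the numbers $A\geq0$ with the following two properties.
\begin{itemize}
\item[(a)] There are constants $c_1,\dots,c_q>0$ with $\dis(H_i,c_i^2H_{0,i})\leq A$ on $\Omega$.
\item[(b)] In each chart, $\sup_{U_2}|\sigma|_H\leq e^A\sup_{W_1}|\sigma|_H$ for all $\sigma\in H^0(U_5,E)$.
\end{itemize}
The maximum principle in a trivialization shows that $\cN(H)$ is finite. Clearly
\begin{equation}\label{lip}
|\cN(H)-\cN(G)|\leq2\sup_M\dis(H,G).
\end{equation}

\begin{lemma}\label{shell}
If $\phi\in C^\infty(W_s)$ and $\db\phi\in L^2$, there is a holomorphic function $\psi$ on $U_{6-s}$ with $\|\phi-\psi\|_{L^2(W_s)}\leq C\|\db\phi\|_{L^2(W_s)}$.
\end{lemma}

\begin{proof}
Put $b=\|\db\phi\|_{L^2(W_s)}$ and use the Euclidean measure. The shell is the union of the bounded pseudoconvex domains $V_j=U_{6-s}\cap\{|z_j|>1+s\}$, $j=1,2$. H\"ormander's estimate \cite{Ho} gives holomorphic functions $\psi_j$ on $V_j$ with $\|\phi-\psi_j\|_{L^2(V_j)}\leq Cb$. Write $\psi_j=\psi_j^++\psi_j^-$, where $\psi_j^-$ collects the negative powers of $z_j$ and $\psi_j^+$ is holomorphic on $U_{6-s}$.

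The functions $\psi_1^+-\psi_2^+$, $\psi_1^-$ and $-\psi_2^-$ have sum $\psi_1-\psi_2$ and involve disjoint sets of monomials in $z_1,z_2$. By orthogonality, each has norm at most $Cb$ in $L^2(V_1\cap V_2)$. The $L^2$ norm of a holomorphic function on a disc is controlled by its norm on an outer annulus. So $\psi_1^-$ has norm at most $Cb$ on $V_1$, and the other two functions have norm at most $Cb$ on $V_2$. Take $\psi=\psi_1^+$.
\end{proof}

In a given chart, consider the finitely many systems $\mathbf e=(e_1,\dots,e_r)$ in which $e_a$ is one of the chosen generators of $\cE_i$ for $m_{i-1}<a\leq m_i$. The functions $f_{\mathbf e}=\det(e_1,\dots,e_r)$ have no common zero outside $\Sigma$. By the \L ojasiewicz inequality there is $\nu\geq1$ such that, in every chart,
\begin{equation}\label{loj}
\max_{\mathbf e}|f_{\mathbf e}|\geq C^{-1}d^{\,\nu}\qquad\text{on }U_1 .
\end{equation}
Put $k_i=\prod_{j<i}(1+r_j)$. Then $k_i=1+\sum_{j<i}r_jk_j$ and $k_{q+1}\leq2^r$.

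\begin{proposition}\label{frame}
Suppose that $H$ satisfies (a), (b) and $|K_H|\leq B$. Fix a chart and a system $\mathbf e$ with $f=f_{\mathbf e}\not\equiv0$. There are sections $v_1,\dots,v_r\in H^0(U_5,E)$ such that
\begin{equation}\label{lift}
v_a\equiv c_i^{-1}f^{k_i}e_a\mod\cE_{i-1}\qquad(m_{i-1}<a\leq m_i),
\end{equation}
and on $U_2$
\[
|v_a|_H\leq C,\qquad|v_1\wedge\dots\wedge v_r|_H\geq C^{-1}|f|^{k_{q+1}}.
\]
The constant $C$ depends on $H$ only through $A$ and $B$.
\end{proposition}

\begin{proof}
By induction on $i$, we construct the sections with $a\leq m_i$ on $U_{6-i/q}$, bounded on $W_{i/q}$. For $i=1$ they are defined by (\ref{lift}) and bounded by (a).

Let $i\geq2$, $m=m_{i-1}$ and $W=W_{(i-1)/q}$. On $W$, consider the section
\[
\mathbf v=v_1\wedge\dots\wedge v_m=\Big(\prod_{j<i}c_j^{-r_j}\Big)f^{k_i-1}e_1\wedge\dots\wedge e_m
\]
of $\det\cE_{i-1}$. The section $e_1\wedge\dots\wedge e_m$ divides $f$, and $|f|\leq C|e_1\wedge\dots\wedge e_m|_{H_0}$. Hence $\mathbf v$ divides $f^{k_i}$, and (a) gives $|f|^{k_i}\leq C|\mathbf v|_H$. By Cramer's rule there are holomorphic sections $\alpha_1,\dots,\alpha_m$ of $\cE_{i-1}^*$ on $W$ with
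\[
f^{k_i}\xi=\sum_{b\leq m}\alpha_b(\xi)v_b\quad(\xi\in\cE_{i-1}),\qquad|\alpha_b|_H\leq C.
\]

For $m<a\leq m_i$, put $e=c_i^{-1}e_a$ and $e^\perp=e-\pi_{i-1}e$. By (a), $|e^\perp|_H\leq C$ on $W$. Since $e$ and $\cE_{i-1}$ are holomorphic, $\db(\pi_{i-1}e)=(\db\pi_{i-1})e^\perp$. Lemma \ref{AB} therefore shows that the functions $\phi_b=\alpha_b(\pi_{i-1}e)$ satisfy $\|\db\phi_b\|_{L^2(W)}\leq C$. Let $\psi_b$ be the holomorphic functions given by Lemma \ref{shell}, and set
\[
v_a=f^{k_i}e-\sum_{b\leq m}\psi_bv_b .
\]
On $W$ this equals $f^{k_i}e^\perp+\sum(\phi_b-\psi_b)v_b$, so it is bounded in $L^2(W)$. As $\Delta|v_a|^2\geq-2B|v_a|^2$, the mean value inequality bounds it on $W_{i/q}$. This completes the induction, and (b) transfers the bounds from $W_1$ to $U_2$.

Finally, $\Delta\log\det(H_0^{-1}H)=2\tr(K_{H_0}-K_H)$ is bounded, so $\log\det(H_0^{-1}H)$ has bounded oscillation on $M$. Together with (a), this gives
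\begin{equation}\label{det}
C^{-1}\leq\det(H_0^{-1}H)\prod c_i^{-2r_i}\leq C\qquad\text{on }M.
\end{equation}
The lower bound follows from (\ref{lift}) and (\ref{det}).
\end{proof}

Given $x\in U_1\setminus\Sigma$, choose $\mathbf e$ with $|f_{\mathbf e}(x)|$ maximal. Then $|f|\geq C^{-1}d(x)^\nu$ on a ball about $x$ of radius $C^{-1}d(x)^\nu$, and this ball is independent of $H$. On it, $(v_a)$ is a frame adapted to the filtration, in which the matrix of $H$ satisfies
\begin{equation}\label{C0}
C^{-1}d(x)^{2\nu k_{q+1}}\leq H\leq C.
\end{equation}
In the induced frame of $\cQ_i$, the metric $H_i$ obeys the same bounds. By (\ref{lift}), the eigenvalues of $c_i^2H_{0,i}$ in that frame lie between $C^{-1}|f|^{2k_i+2}$ and $C$. Therefore
\begin{equation}\label{log}
\dis(H_i,c_i^2H_{0,i})\leq C(A,B)\,\ell\qquad\text{on }X.
\end{equation}

The next lemma will be used to verify (b). For $w\in\mathbb C^{n-1}$ with $\max|w_j|<3$, let $D_w=\{|z_1|\leq4\}\times\{w\}$ and $d_w=\min_{D_w}d$. Projecting a cover of $\{d<\delta\}$ by $O(\delta^{4-2n})$ balls, we see that $\{w:d_w<\delta\}$ has measure $O(\delta^2)$. Hence
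\begin{equation}\label{dw}
\int d_w^{-1}\,dw<\infty .
\end{equation}

\begin{lemma}\label{disc}
Let $\sigma\in H^0(U_5,E)$ and write $L_G=\log(1+|\sigma|_G^2)$. If $G$ is a smooth metric on $E|_X$ and $d_w>0$, then
\begin{equation}\label{D1}
\sup_{D_w}L_G\leq\sup_{W_1}L_G+C\sup_{D_w}|F_G|_G .
\end{equation}
If $H$ is smooth on $M$ and $|K_H|\leq B$, then for every $p>0$
\begin{equation}\label{D2}
\sup_{U_2}L_H\leq C_p\big(B+\|L_H\|_{L^p(U_3)}\big).
\end{equation}
The constants are independent of $\sigma$, $G$ and $H$.
\end{lemma}

\begin{proof}
On $D_w$ we have $\partial_1\partial_{\bar1}L_G\geq-C|F_G|$, and $\partial D_w\subset W_1$. The maximum principle gives (\ref{D1}). Since $\Delta L_H\geq-2B$, (\ref{D2}) follows from the local maximum principle \cite[Theorem 9.20]{GT}, which holds for all $p>0$.
\end{proof}

By taking $p$ small in (\ref{D2}) we can absorb any polynomial singularity, in the spirit of Domar's bounds for subharmonic minorants \cite{Dom}.

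\section{Local $C^1$-estimate and compactness}

\begin{lemma}\label{reg}
Let $0<R,\theta\leq1$, and let $H(t)$ solve (\ref{flow}), with $|K_H|\leq B$, on a coordinate cylinder $B_R(x)\times[t_0-R^2,t_0]$. Suppose that $\theta^2\leq H(t_0)\leq1$ in a holomorphic frame on $B_R(x)$. Then at $(x,t_0)$ the $k$-th derivatives of the matrix $H$ are bounded by $C_k(\theta R)^{-k}$, and
\[
|\nabla^kF_H|_H\leq C_k(\theta R)^{-k-2}.
\]
Here $C_k$ depends only on $k$, $r$, $B$ and the coefficients of $\omega$ in the chart.
\end{lemma}

\begin{proof}
Up to a factor $e^{2B}$, the bounds on $H$ hold on the whole cylinder. Let $T_j=H^{-1}\partial_jH$ and $|T|^2=\sum|T_j|_H^2$. We have $F_{j\bar k}=-\nabla_{\bar k}T_j$ and $\partial_tT_m=-2\nabla_mK_H$. The Bianchi identity gives
\[
\partial_tT_m-2g^{j\bar k}\nabla_j\nabla_{\bar k}T_m=2(\partial_mg^{j\bar k})\nabla_{\bar k}T_j .
\]
Applying (\ref{heat}) to the $T_m$ and to the frame vectors, we obtain
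\[
(\Delta-\partial_t)|T|^2\geq|\nabla T|^2-C|T|^2,\qquad(\Delta-\partial_t)\tr H\geq C^{-1}\theta^2|T|^2 .
\]
Let $\varphi$ be a standard cut-off function, zero on the parabolic boundary and one on the cylinder of radius $R/2$. Then $(\Delta-\partial_t)(\varphi^2|T|^2)\geq-CR^{-2}|T|^2$. So $\varphi^2|T|^2+C'(\theta R)^{-2}\tr H$ is a subsolution for large $C'$, and $|T|\leq C(\theta R)^{-1}$ on the smaller cylinder.

Dilate parabolically by $(\theta R)^{-1}$, and make a constant change of frame so that $H(x,t_0)=\Id$. The bounds on $T$ and $K_H$ show that $H$, $H^{-1}$ and $\partial H$ are bounded on the cylinder of radius $1/2$. Interior $L^p$ and Schauder estimates for
\[
\partial_tH=\Delta H-2g^{j\bar k}(\partial_{\bar k}H)H^{-1}\partial_jH
\]
now bound all derivatives. It remains to undo the dilation and the change of frame, using $H(x,t_0)\leq1$.
\end{proof}

Put $N=\nu(2^r+1)$. Lemma \ref{reg} and (\ref{C0}) immediately give the following.

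\begin{proposition}\label{cond}
Suppose that $H(t)$ solves (\ref{flow}) on $M\times[t_0-1,t_0]$, with $|K_H|\leq B$ and $\cN(H(t_0))\leq A$. Then $|\nabla^kF_{H(t_0)}|\leq C_k(A,B)\,d^{-(k+2)N}$ on $X$.
\end{proposition}

The point of the next proposition is that $A_*$ does not depend on the bound assumed for $\cN$.

\begin{proposition}\label{improve}
For each $B$ there is a constant $A_*(B)$ with the following property. Let $H^j=H^j(t_j)$, where $H^j(t)$ solves (\ref{flow}) on $M\times[t_j-1,t_j]$ with mean curvature bounded by $B$. Assume that
\[
\sup_j\cN(H^j)<\infty,\qquad\limsup_j\|K_{H^j}\|_{L^2}\leq\kappa .
\]
Then:
\begin{enumerate}
\item suitable constant multiples of $H^j_i$ converge to $\hat H_i$ in $C^\infty_{loc}(X)$, and $|\nabla^k\beta_{H^j}|_{H^j}\to0$ locally uniformly on $X$ for every $k$;
\item $\limsup_j\cN(H^j)\leq A_*(B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
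(1) Near a point of $X$, use the frames of (\ref{C0}). By Lemma \ref{reg}, the matrices of $H^j$ and their inverses are bounded in every $C^k$. Since the frames are adapted to the filtration, the same is true of the induced metrics, and the matrices of $\beta_{H^j}$ are bounded in every $C^k$. By Lemma \ref{AB}, $\beta_{H^j}\to0$ in $L^2$, hence locally with all derivatives.

Let $c_{i,j}$ be the constants in (a) for $H^j$. By (\ref{lift}), the metrics $c_{i,j}^{-2}H^j_i$ and their inverses are bounded in every $C^k$ in the frame $(f^{k_i}e_a)$ of $\cQ_i$, which is independent of $j$. Any subsequential limit satisfies (\ref{HE}), by (\ref{GC}), Lemma \ref{AB} and (\ref{log}). It is therefore a multiple of $\hat H_i$. Normalizing at one point gives convergence of the whole sequence.

(2) By (1), property (a) holds for large $j$ with $A=1+\max_i\sup_\Omega\dis(\hat H_i,H_{0,i})$. For (b), fix a chart and take any $\sigma_j\in H^0(U_5,E)$ with $\sup_{W_1}|\sigma_j|_{H^j}=1$. Put $L_j=\log(1+|\sigma_j|^2_{H^j})$. For almost every $w$, (\ref{D1}) gives
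\[
\sup_{D_w}L_j\leq\log2+C\sup_{D_w}|F_{H^j}| .
\]
By Proposition \ref{cond}, the right side is $O(d_w^{-2N})$ uniformly in $j$. By (1) and (\ref{GC}), it converges to $\log2+C\sup_{D_w}|F_{\hat H}|$. Take $p=1/(2N)$. By (\ref{dw}) and dominated convergence,
\[
\limsup_j\int_{U_3}L_j^p\leq C\int\Big(1+\sup_{D_w}|F_{\hat H}|\Big)^p dw<\infty .
\]
This bound involves only $\hat H$ and the fixed data. Now (\ref{D2}) bounds $\limsup_j\sup_{U_2}L_j$ by a constant which depends on $B$, but on neither of the sequences $H^j$, $\sigma_j$.
\end{proof}

\section{Uniform curvature estimate}

We first construct the flows with which the continuity argument begins.

\begin{proposition}\label{start}
There are a constant $A_1$ and smooth solutions $\tilde H^j(t)$ of (\ref{flow}) on $M\times[0,\infty)$, with initial metrics depending on $j$, such that
\[
\limsup_{j\to\infty}\sup_{M\times[1,\infty)}|K_{\tilde H^j(t)}|\leq\kappa,\qquad\cN(\tilde H^j(2))\leq A_1 .
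\]
\end{proposition}

\begin{proof}
Fix an open set $\Omega'$ with $\Omega\Subset\Omega'\Subset X$. Identify $E$ with $Gr(E)$ over $X$ by means of $H_0$.

\emph{Step 1: truncating $\hat H_i$.} Let $P$ be a metric on $\cQ_i|_X$ with $\dis(P,H_{0,i})\leq C\ell$ and $K_P\in L^1$. For $0<\varepsilon\leq1$, put $P_\varepsilon=P+\varepsilon H_{0,i}$. This is the metric induced on the diagonal of $(\cQ_i,P)\oplus(\cQ_i,\varepsilon H_{0,i})$. Curvature decreases in subbundles, so (\ref{Gam}) gives
\[
K_{P_\varepsilon}-\lambda_i\leq\eta_\varepsilon\Id,\qquad
\eta_\varepsilon=|K_P-\lambda_i|+C\Gamma\sup_{v\neq0}\frac{\varepsilon|v|^2_{H_{0,i}}}{|v|^2_{P_\varepsilon}} .
\]
The last supremum is at most one, and tends to zero pointwise as $\varepsilon\to0$. By Lemma \ref{stokes}, the function $\tr(K_{P_\varepsilon}-\lambda_i)=-\frac12\Delta\log\det(\hat H_i^{-1}P_\varepsilon)$ is integrable with integral zero. Since $|K_{P_\varepsilon}-\lambda_i|\leq2r_i\eta_\varepsilon-\tr(K_{P_\varepsilon}-\lambda_i)$, dominated convergence yields
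\[
\limsup_{\varepsilon\to0}\|K_{P_\varepsilon}-\lambda_i\|_{L^1}\leq2r_i\|K_P-\lambda_i\|_{L^1}.
\]
Also $P_\varepsilon\to P$ in $C^\infty_{loc}(X)$, and $\dis(P_\varepsilon,H_{0,i})\leq\dis(P,H_{0,i})+1$.

Apply this operation to $\hat H_i$. Then apply it on $\cQ_i^*$ to the dual of the result, and dualize back. We obtain metrics $G_i$, each uniformly equivalent to $H_{0,i}$, for which $|K_{G_i}-\lambda_i|$ is as small as we wish in $L^1(X)$ and in $C^0(\Omega')$. The sum $G=\bigoplus G_i$ satisfies
\begin{equation}\label{G0}
\dis(G,H_0)\leq C_0\ell,
\end{equation}
where $C_0$ is independent of the truncation parameters.

\emph{Step 2: scaling the extensions.} For $\tau\geq1$, consider the metrics $G^\tau=\bigoplus\tau^{2i}G_i$ and $H_0^\tau=\bigoplus\tau^{2i}H_{0,i}$ on $E|_X$. Both have second fundamental form $\beta_0$. The scaling multiplies norms on $\mathrm{Hom}(\cQ_j,\cQ_i)$ by $\tau^{i-j}$, so (\ref{GC}) gives
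\[
|K_{G^\tau}|_{G^\tau}\leq\kappa+\sum_i|K_{G_i}-\lambda_i|+C\tau^{-1}\big(|\partial_G^{gr}\beta_0|_G+|\beta_0|_G^2\big).
\]
The last bracket is integrable, by (\ref{Gam}) and because $D_{G_i}-D_{H_{0,i}}\in L^2$ by Lemma \ref{two}(1). Choosing first $G$ and then $\tau$, we make $(|K_{G^\tau}|-\kappa)_+$ arbitrarily small in $L^1(X)$ and in $C^0(\Omega')$. In the same way, (\ref{GC}) and (\ref{Gam}) give
\begin{equation}\label{Ftau}
|F_{H_0^\tau}|_{H_0^\tau}\leq Cd^{-N_0}\qquad\text{uniformly in }\tau\geq1.
\end{equation}

\emph{Step 3: smoothing.} Fix $G$ and $\tau$, and put $h=H_0^{-1}G^\tau$. Both $h$ and $h^{-1}$ are bounded, and $D_{H_0}h\in L^2$ by Lemma \ref{two}(1). The identity
\[
K_{H_0h}=K_{H_0}+\ii\Lambda_\omega\db(h^{-1}\partial_{H_0}h)
\]
then shows that $\Lambda_\omega\db\partial_{H_0}h\in L^1$. The metric $\tilde H=\chi_\delta G^\tau+(1-\chi_\delta)H_0$ is smooth on $M$. By the same identity,
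\[
\int_{d\leq2\delta}|K_{\tilde H}|\leq C(G,\tau)\int_{d\leq2\delta}\big(\delta^{-2}+|D_{H_0}h|^2+|\Lambda_\omega\db\partial_{H_0}h|\big),
\]
which tends to zero with $\delta$. On $\{d\leq2\delta\}$ we have $\dis(\tilde H,H_0^\tau)\leq C(G,\tau)$. Elsewhere $\dis(\tilde H,H_0^\tau)=\dis(G,H_0)$, which is controlled by (\ref{G0}).

We can therefore choose smooth metrics $\tilde H^j$ on $E$ and numbers $\tau_j\geq1$ with the following properties. The functions $\zeta_j=(|K_{\tilde H^j}|-\kappa)_+$ tend to zero in $L^1(M)$ and are at most one on $\Omega'$. The functions $\dis(\tilde H^j,H_0^{\tau_j})$ are bounded in $L^1(X)$ and in $C^0(\Omega)$.

\emph{Step 4: running the flow.} Let $\tilde H^j(t)$ start at $\tilde H^j$. By (\ref{sub}), $|K_{\tilde H^j(t)}|\leq\kappa+e^{t\Delta}\zeta_j$. The heat kernel of $\Delta$ is bounded for $t\geq1$, which proves the first assertion.

The kernel is also bounded on $\Omega\times(M\setminus\Omega')$ for all $t>0$, and $e^{t\Delta}$ preserves integrals. So $|K_{\tilde H^j(t)}|$ is bounded in $C^0(\Omega)$ and in $L^1$, uniformly in $j$ and $t\geq0$. Since $\dis(\tilde H^j(2),\tilde H^j)\leq\int_0^2|K_{\tilde H^j(t)}|\,dt$, the functions
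\[
\varrho_j=\dis(\tilde H^j(2),H_0^{\tau_j})
\]
are bounded in $C^0(\Omega)$ and in $L^1$. This gives (a) for $\tilde H^j(2)$, with $c_i=\tau_j^i$.

For (b), suppose that $\sup_{W_1}|\sigma|_{\tilde H^j(2)}=1$. By (\ref{D1}) for the metric $H_0^{\tau_j}$ and by (\ref{Ftau}),
\[
\log(1+|\sigma|^2_{\tilde H^j(2)})\leq Cd_w^{-N_0}+2\varrho_j\qquad\text{on }D_w .
\]
By (\ref{dw}), the right side is bounded in $L^{1/N_0}(U_3)$. Now (\ref{D2}) gives (b), with a constant independent of $j$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Put $A=1+\max\{A_1,A_*(\kappa+1)\}$. We claim that, for all large $j$,
\[
\cN(\tilde H^j(t))<A\qquad\text{for all }t\geq2 .
\]
The inequality holds at $t=2$, and the left side is continuous in $t$ by (\ref{lip}). If the claim fails, then for infinitely many $j$ there is $t_j>2$ with $\cN(\tilde H^j(t_j))=A$. Proposition \ref{improve} applies to these metrics and gives $A\leq A_*(\kappa+1)$, a contradiction.

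Let $H(t)$ be any solution. Comparing it with one such $\tilde H^j(t)$, and using (\ref{equiv}) and (\ref{lip}), we get
\begin{equation}\label{Nbd}
\sup_{t\geq0}\cN(H(t))<\infty .
\end{equation}
The mean curvature of $H(t)$ is bounded by (\ref{sub}). Proposition \ref{cond} gives (\ref{main}) for $t\geq1$. For $t\leq1$ it follows from smoothness on $M\times[0,1]$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
(1) We first show that $\lim_{t\to\infty}\|K_{H(t)}\|_{L^2}\leq\kappa$. For Gauduchon $\omega$ this is known from \cite{CLZZ}; here it also follows by comparison with the flows above. Fix $j$. By (\ref{equiv}), there are times $t_m\to\infty$ at which $D_H-D_{\tilde H^j}$ tends to zero in $L^2$. The two flows are uniformly equivalent, so Lemma \ref{reg} applies to both in the frames (\ref{C0}) of $H(t_m)$. The difference of the connections thus tends to zero locally with all derivatives. Hence $\tr K_{H(t_m)}^2-\tr K^2_{\tilde H^j(t_m)}\to0$ pointwise on $X$. By bounded convergence and the monotonicity of $\|K_{H(t)}\|_{L^2}$,
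\[
\lim_{t\to\infty}\|K_{H(t)}\|_{L^2}\leq\sup_{M\times[1,\infty)}|K_{\tilde H^j}|,
\]
and we let $j\to\infty$.

By (\ref{Nbd}), Proposition \ref{improve} now applies along every sequence of times tending to infinity. So suitable multiples of $H_i(t)$ converge to $\hat H_i$, and $\beta_{H(t)}\to0$, locally with all derivatives. Let $\Phi_t$ be $\bigoplus(\hat H_i^{-1}H_i(t))^{-1/2}$ followed by the $H(t)$-orthogonal identification of $Gr(E)$ with $E$. The assertion follows from (\ref{GC}).

(2) Write $H=H(t)$. All constants $C$ below are independent of $t$. By (\ref{Nbd}) and (\ref{log}), $u_i(H)$ differs from a constant by at most $C\ell$. Then (\ref{CW}) and Lemma \ref{stokes} give
\[
\int_{d\leq\delta}|\beta_H|^2\leq\sum_i\int_X(1-\chi_\delta)\big(\tfrac12\Delta u_i(H)+C\big)\leq C\delta^2(1-\log\delta).
\]
Summing over dyadic $\delta$ and using Lemma \ref{AB}, we obtain
\begin{equation}\label{wt}
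\int\ell\,|\beta_{H(t)}|^2\leq C\qquad(t\geq0).
\end{equation}

Choose a resolution $\tilde M\to M$, biholomorphic over $X$, on which the filtration extends to a filtration of the pull-back of $E$ by subbundles. For fixed $t$, all forms below are smooth on $\tilde M$. For a path of metrics $G_s$, $0\leq s\leq1$, recall the Bott-Chern form
\[
\cR(G_1,G_0)=\ii\int_0^1\tr(G_s^{-1}\partial_sG_s\,F_{G_s})\,ds .
\]
We write $\equiv$ for equality modulo $\operatorname{Im}\partial+\operatorname{Im}\db$. By \cite[Propositions 6 and 7]{Do}, $\cR$ is independent of the path up to $\equiv$, and
\begin{gather*}
\tr(F_H\wedge F_H)-\tr(F_{H_0}\wedge F_{H_0})=2\ii\partial\db\cR(H,H_0),\\
\cR(H,H_0)\equiv\sum_i\cR(H_i,H_{0,i})-\ii\tr(\beta_H\wedge\beta_H^*)+\ii\tr(\beta_0\wedge\beta_0^*).
\end{gather*}
Pointwise, $n(n-1)\tr(F_H\wedge F_H)\wedge\omega^{n-2}=(|F_H|^2-|K_H|^2)\omega^n$. It therefore suffices to bound $\int\cR(H_i,H_{0,i})\wedge\Theta$, where $\Theta=\ii\partial\db\omega^{n-2}$. Replacing $H_{0,i}$ by $c_i^2H_{0,i}$ changes $\cR$ by a constant multiple of the closed form $\tr F_{H_{0,i}}$. This does not affect the integral, as $\Theta$ is exact.

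Write $H_i=c_i^2H_{0,i}e^S$, so that $|S|\leq C\ell$ by (\ref{log}). Use the path $G_s=c_i^2H_{0,i}e^{sS}$. The $(1,1)$-forms $\xi_s=\ii\tr(\partial_{G_s}S\wedge\db S)$ are nonnegative, and
\[
\partial_s\big(\ii\tr(SF_{G_s})\big)=\xi_s-\tfrac12\ii\partial\db\tr S^2 .
\]
Consequently,
\begin{gather*}
\cR(H_i,c_i^2H_{0,i})\equiv\ii\tr(SF_{H_{0,i}})+\int_0^1(1-s)\xi_s\,ds,\\
\int_0^1\!\!\int\Lambda_\omega\xi_s\,dv\,ds=\int\tr\big(S(K_{H_i}-K_{H_{0,i}})\big)\,dv .
\end{gather*}
Nonnegativity gives $|\xi_s|\leq C\Lambda_\omega\xi_s$, and (\ref{GC}) gives $|K_{H_i}|\leq C(1+|\beta_H|^2)$. With (\ref{Gam}), we conclude that
\[
\Big|\int\cR(H_i,H_{0,i})\wedge\Theta\Big|\leq C\int\ell\,\big(1+|\beta_H|^2+|\beta_0|^2\big).
\]
The right side is bounded by (\ref{wt}).

(3) Let $x\in V\cap\Sigma$, and choose $i$ with $s_i(x)=0$. By Lemma \ref{two}(2), $\bigotimes_{j\leq i}\det\hat H_j$ is a constant multiple of the fixed metric on $\det\cE_i$. So, by the proof of (1), the gradient of $u=u_i(H(t))$ tends to zero locally uniformly on $X$.

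Take coordinates centred at $x$ whose $z_1$-axis is not contained in the tangent cone of $\Sigma$. Then $d\geq C^{-1}|z_1|$ on the disc $D(R)$ of small radius $R$ in this axis. On that disc $u$ has a logarithmic pole at $x$, and $\partial_1\partial_{\bar1}u\geq-C|F_{H(t)}|$ elsewhere. The outward flux of $u$ through $\partial D(R)$ is thus at least $4\pi-C\int_{D(R)}|F_{H(t)}|$. The flux tends to zero, so
\[
\liminf_{t\to\infty}\int_{D(R)}|F_{H(t)}|\geq C^{-1},
\]
with $C$ independent of $R$. Since $\int_{D(R)}d^{-a}\leq C_aR^{2-a}$, we get $\liminf_t\sup_Vd^a|F_{H(t)}|\geq(CC_a)^{-1}R^{a-2}$. Let $R\to0$.
\end{proof}

\section{Sharp curvature estimate in rank two}

In this case we can compare $H(t)$ with the standard one-instanton on the planes normal to $\Sigma$. The symbol $\asymp$ means equality up to positive factors bounded above and below independently of $t$.

\begin{proof}[\bf Proof of Theorem \ref{T3}]
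Choose the charts of Section 3 so that, in each one, either $\overline{U_6}\cap\Sigma=\varnothing$, or $s_1=z_1e_1+z_2e_2$ for a trivialization of $\cE_1$ and a holomorphic frame $e_1,e_2$ of $E$. Fix $x_0\in\Omega$, define $c_i(t)>0$ by $H_i(t)=c_i(t)^2H_{0,i}$ at $x_0$, and put $\epsilon=c_1/c_2$. By (\ref{Nbd}), (a) holds with these constants, uniformly in $t$. By the proof of Theorem \ref{T2}(1),
\[
\frac{d}{dt}\log c_i=-\tr\big((\pi_i-\pi_{i-1})K_{H(t)}\big)(x_0)\to-\lambda_i .
\]
Hence
\begin{equation}\label{rate}
t^{-1}\log\epsilon(t)\to-(\lambda_1-\lambda_2).
\end{equation}
We now work in a chart of the second kind. Fix $t\geq1$, and write $H=H(t)$ and $z=(z',z'')$ with $z'=(z_1,z_2)$.

\emph{A normalized frame.} The section $v_0=s_1/c_1$ is a frame of $\cE_1$ on $W_0$, with $|v_0|_H\asymp1$ there. So the construction in Proposition \ref{frame} needs no power of $f$. It gives holomorphic functions $\psi_1,\psi_2$ on $U_5$ such that the sections $v_a=e_a/c_2-\psi_av_0$ are bounded on $W_1$. We have
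\[
z_1v_1+z_2v_2=\phi\,v_0,\qquad\phi=\epsilon-z_1\psi_1-z_2\psi_2 .
\]
Thus $\phi$ is bounded on $W_1$, hence on $U_5$ by the maximum principle. It follows that $\epsilon\leq C$. By the Schwarz lemma, $\phi-\epsilon=z_1\phi_1+z_2\phi_2$ with bounded holomorphic $\phi_a$. Replace $v_a$ by $v_a-\phi_av_0$. Then, on $U_2$,
\begin{equation}\label{vv}
z_1v_1+z_2v_2=\epsilon v_0,\qquad|v_0|_H+|v_1|_H+|v_2|_H\leq C,\qquad|v_1\wedge v_2|_H\asymp\epsilon .
\end{equation}
The second relation comes from (b). The third follows from the first, from $v_0\wedge v_2=z_1e_1\wedge e_2/(c_1c_2)$, and from (\ref{det}).

\emph{The model metric.} Let $\gamma=\gamma(z'')$ be the Hermitian metric on $\mathbb C^2$ with inverse $(g^{j\bar k}(0,z''))_{j,k\leq2}$, and put $y=|z'|_\gamma^2$. In the frame $v_1,v_2$, define $G$ by
\[
|\xi|_G^2=\frac{\epsilon^2|\xi|_\gamma^2+(y+2\epsilon)|z'\wedge\xi|_\gamma^2}{y+\epsilon},\qquad\xi\in\mathbb C^2 .
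\]
Relative to $\gamma$, its eigenvalues are $\epsilon^2/(y+\epsilon)$ along $z'$ and $y+\epsilon$ on the orthogonal line. Hence $\det G=\epsilon^2\det\gamma\asymp\det H$.

On each slice $z''=\mathrm{const}$, the mean curvature of $G$ with respect to $\gamma$ vanishes. Indeed, it is trace-free, and by $U(2)$-invariance it is diagonal with respect to these two lines. If $\pi$ is the projection onto $\mathbb Cz'$, then
\[
\tfrac12\Delta_\gamma\log|z'|_G^2=\tfrac12\Delta_\gamma\log\frac y{y+\epsilon}=\frac{\epsilon^2}{y(y+\epsilon)^2}=|\db\pi|_G^2 .
\]
By the Gauss-Codazzi equation, the entry along $z'$ is zero.

Put $\rho=(|z'|^2+\epsilon)^{1/2}$, and fix a point at which $\rho=\rho_0$. If $|z'|^2\leq\epsilon$ there, use the frame $(v_1/\rho_0,v_2/\rho_0)$. Otherwise assume by symmetry that $|z_1|\geq|z_2|$, and use $(v_0,v_2/\rho_0)$. Set $\zeta=z'/\rho_0$ and $\epsilon'=\epsilon/\rho_0^2$. In the first frame, $G$ is given by its defining formula with $(z',\epsilon)$ replaced by $(\zeta,\epsilon')$. In the second, the vector with components $(\alpha,b)$ has squared norm
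\[
\frac{|\alpha\zeta+\epsilon'(0,b)|_\gamma^2+(|\zeta|_\gamma^2+2\epsilon')|\zeta\wedge(0,b)|_\gamma^2}{|\zeta|_\gamma^2+\epsilon'} .
\]
This is positive definite when $\zeta_1\neq0$, even for $\epsilon'=0$. In both cases the matrix of $G$ is a smooth positive definite function of $(\zeta,z'',\epsilon')$ near a fixed compact set. So $G\asymp\Id$ on a ball of radius $\rho_0/C$ about the point. Moreover, the components $(F_G)_{j\bar k}$ are $O(\rho^{-2})$ for $j,k\leq2$, and $O(\rho^{-1})$ otherwise. As $g^{j\bar k}(z)-g^{j\bar k}(0,z'')=O(\rho)$, the equation on the slices gives $|K_G|\leq C/\rho$.

\emph{Comparison.} The complex Hessian of $\rho$ in $z'$ is at least $(4\rho)^{-1}\Id$, so $\Delta\rho\geq(C\rho)^{-1}$. By (\ref{boch}), the nonnegative function
\[
\log\big(1+\tr(G^{-1}H)\big)+C'\rho
\]
is $\Delta$-subharmonic on $U_2$ for large $C'$. By (\ref{vv}) and the choice of frames, $\tr(G^{-1}H)\leq C\rho^{-2}$. The function is therefore bounded in $L^1(U_2)$, and hence pointwise on $U_{3/2}$. Since $\det G\asymp\det H$, we obtain $H\asymp G$ on $U_{3/2}$.

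Lemma \ref{reg}, with $R\asymp\rho_0$ and $\theta\asymp1$, now gives $|\nabla^kF_H|\leq C_k\rho^{-k-2}$ on $U_1$. In charts of the first kind, the required upper bound follows from Theorem \ref{T1} and $\epsilon\leq C$. This proves the upper bound on $M$, and Theorem \ref{T2}(3) then forces $\epsilon(t)\to0$.

On the $z_1$-axis we have $|v_1|_H^2\asymp\epsilon^2/(|z_1|^2+\epsilon)$, and the function $\log|v_1|_H^2+C|z_1|^2\sup_M|F_H|$ is subharmonic. Compare its value at the origin with its values on the circle $|z_1|^2=L\epsilon<1$:
\[
\log(1+L)\leq C+CL\epsilon\sup_M|F_H| .
\]
Fixing $L$ large, we get $\sup_M|F_{H(t)}|\geq(C\epsilon(t))^{-1}$ for all large $t$. The last assertion of the theorem follows from the two bounds and (\ref{rate}).
\end{proof}

\end{document}
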